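\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The sharp time of instability in the mean field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We sample $N$ Newtonian particles independently from a linearly unstable homogeneous Vlasov equilibrium with maximal growth rate $\gamma$. We prove that they leave the equilibrium at time $\frac1{2\gamma}\log N$, up to an error that is bounded in probability and an explicit $\log\log N$ correction for multiple roots. They then follow a random Vlasov solution, selected by their initial fluctuation. The result covers $\mathcal C^2$ potentials in every dimension, and the Coulomb potential without cutoff in dimensions one and two.
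\end{abstract}

\section{Introduction}

We study $N$ particles $Z_i=(X_i,V_i)\in\T^d\times\R^d$, with $\T^d=\R^d/\Z^d$, that move according to
\begin{equation}\label{Newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K(X_i-X_j),\qquad K=-\nabla\Phi .
\end{equation}
The potential $\Phi$ is even, and $K(0)=0$ by convention. Three classes of potentials are allowed.
\begin{itemize}
\item {\bf A1.} $d\ge1$ and $\Phi\in\mathcal C^2(\T^d)$.
\item {\bf A2.} $d=1$ and $\Phi$ is a multiple of the Coulomb potential $|x|-x^2$, $|x|\le\frac12$.
\item {\bf A3.} $d\ge2$, $\Phi\in \mathcal C^2(\T^d\setminus\{0\})$, and $|\nabla^j\Phi(x)|\le C|x|^{-j}$ for $j=1,2$. This includes the attractive and repulsive Coulomb potentials in dimension two.
\end{itemize}
In each case \eqref{Newton} has a global flow, defined almost everywhere, which preserves Lebesgue measure (see the appendix). The empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{Z_i(t)}$ is expected to follow the Vlasov equation
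\begin{equation}\label{Vlasov}
\partial_tf+v\cdot\nabla_xf+E[f]\cdot\nabla_vf=0,\qquad E[f]=K\star f:=\int K(\cdot-x')f(dx'dv').
\end{equation}
We measure closeness with the Monge--Kantorovich distance $W_1$.

On bounded time intervals, this limit is due to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob} in case {\bf A1}; for {\bf A2} see Hauray \cite{Hau}. Singular forces were treated in \cite{HJ,JW,BDJ}, and with a cutoff in \cite{LP,FP}. Duerinckx and Jabin \cite{DJ} recently obtained the limit and the central limit theorem for a class of forces that contains the two-dimensional Coulomb force; see also Nam and Nguyen \cite{NN} for systems with vanishing noise. These two works concern bounded time intervals.

On longer intervals the stability of the limit matters. Near stable equilibria, Caglioti and Rousset \cite{CR} reach times polynomial in $N$. Near unstable ones, Jain, Bouchet and Mukamel \cite{JBM} predicted from the linear theory that fluctuations of size $N^{-1/2}$ destroy the equilibrium in a time of order $\log N$. The closest rigorous result is the following.

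\begin{theorem}[Han-Kwan and Nguyen \cite{HKN}]\label{thm-HKN}
In cases {\bf A1} and {\bf A2}, let $f_\infty(v)$ be a smooth, radial, rapidly decaying equilibrium with $|\nabla\log f_\infty|\le C\la v\ra$ that satisfies the Penrose instability condition. For all small enough $\alpha>0$, there are configurations with $W_1(\mu_N(0),f_\infty)\asymp N^{-\alpha}$ and times $t_N=O(\log N)$ such that $\limsup_N W_1(\mu_N(t_N),f_\infty)>0$.
\end{theorem}

These configurations are seeded with a growing mode that is much larger than the sampling noise. The behavior of configurations that converge faster is left open in \cite{HKN}. In particular, Theorem \ref{thm-HKN} does not apply to particles drawn from $f_\infty$ itself, which are the subject of this paper.

By an \emph{equilibrium} we mean a positive probability density $f_\infty\in\mathcal C^3(\R^d)$ that decays, with its derivatives up to order three, faster than any power of $|v|$, and satisfies for some $p$
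\begin{equation}\label{logder}
|\nabla\log f_\infty|\le C\la v\ra^p,\qquad\text{and in case {\bf A3} also}\quad|\nabla^2\log f_\infty|\le C\la v\ra^p .
\end{equation}
No symmetry is required. For $k\in2\pi\Z^d$ and $\Re\lambda>0$, set
$$
D_k(\lambda)=1-\widehat\Phi_k\int\frac{ik\cdot\nabla f_\infty}{\lambda+ik\cdot v}\,dv,\quad
e_{k,\lambda}=\widehat\Phi_k\frac{ik\cdot\nabla f_\infty}{\lambda+ik\cdot v}e^{ik\cdot x},\quad
\phi_{k,\lambda}=\frac{e^{-ik\cdot x}}{\lambda+ik\cdot v}.
$$

\begin{definition}
The equilibrium is \emph{unstable} if some $D_k$ has a zero with $\Re\lambda>0$. Then $\gamma$ denotes the largest real part of a zero, and $m$ the largest multiplicity of a zero with real part $\gamma$. We let $\Sigma$ be the set of pairs $(k,\lambda)$ such that $\Re\lambda=\gamma$ and $\lambda$ is a zero of $D_k$ of multiplicity $m$.
\end{definition}

The Penrose condition of \cite{HKN} implies instability in this sense. The set $\Sigma$ is finite and invariant under $(k,\lambda)\mapsto(-k,\bar\lambda)$. Let $\mathcal E$ be the space of real functions $a=\sum_\Sigma a_{k,\lambda}e_{k,\lambda}$, with norm $|a|^2=\sum|a_{k,\lambda}|^2$. Proposition \ref{prop-Fa} associates with each $a\in\mathcal E$ a solution $F_a$ of \eqref{Vlasov}, defined for all $t\in\R$, with
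$$
F_a(t)=f_\infty+\sum_\Sigma a_{k,\lambda}e^{\lambda t}e_{k,\lambda}+O(e^{2\gamma t})\qquad\text{as }t\to-\infty .
$$
Define $T_N$ by $T_N^{m-1}e^{\gamma T_N}=\sqrt N$, so that
$$
T_N=\frac1{2\gamma}\log N-\frac{m-1}\gamma\log\log N+O(1),
$$
and define the random amplitude
\begin{equation}\label{aN}
a_N=\sum_{(k,\lambda)\in\Sigma}\frac{m\,e^{iT_N\Im\lambda}}{D_k^{(m)}(\lambda)}\Big(\frac1{\sqrt N}\sum_{j=1}^N\phi_{k,\lambda}(Z_j(0))\Big)e_{k,\lambda}\in\mathcal E .
\end{equation}

\begin{theorem}\label{thm-main}
Consider {\bf A1}, {\bf A2} or {\bf A3}. Let $f_\infty$ be an unstable equilibrium, and let $Z_1(0),\dots,Z_N(0)$ be independent with law $f_\infty$.
\begin{enumerate}
\item[(i)] For every $S\ge0$,
$$
\sup_{0\le t\le T_N+S}W_1\big(\mu_N(t),F_{a_N}(t-T_N)\big)\to0\qquad\text{in probability.}
$$
\item[(ii)] There is $\delta_0>0$ such that, for $0<\delta\le\delta_0$, the escape time
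$\Theta^\delta_N=\inf\{t\ge0:W_1(\mu_N(t),f_\infty)\ge\delta\}$ satisfies
$$
\lim_{S\to\infty}\limsup_{N\to\infty}\PP\big(|\Theta_N^\delta-T_N|>S\big)=0 .
$$
\item[(iii)] Suppose that $\Sigma$ has two elements. For all but countably many $\delta\le\delta_0$, there is a constant $c_\delta$ such that $2\gamma(\Theta_N^\delta-T_N)-c_\delta$ converges in law to the Gumbel distribution, whose distribution function is $\exp(-e^{-y})$.
\end{enumerate}
\end{theorem}

Thus the mean field limit holds at all times $t_N$ with $T_N-t_N\to+\infty$, and breaks down at $T_N+O(1)$. Analogous statements are classical for stochastic dynamics near an unstable point \cite{DPV,Day,Bak}. Here the dynamics is deterministic and has no dissipation.

Theorem \ref{thm-main} removes the smallness of $\alpha$ in Theorem \ref{thm-HKN}.

\begin{corollary}\label{cor-rates}
Under the same assumptions on $\Phi$ and $f_\infty$, let $0<\alpha<\frac1{2d}$, or let $\alpha=\frac1{2d}$ and $d\ge2$. There are configurations with $W_1(\mu_N(0),f_\infty)\asymp N^{-\alpha}$ and times $t_N=T_N+O(1)$ such that $\liminf_NW_1(\mu_N(t_N),f_\infty)\ge\delta_0$. No configurations converge at a rate $\alpha>\frac1{2d}$.
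\end{corollary}

It also gives an instability result for Coulomb particles in higher dimensions.

\begin{corollary}\label{cor-Coulomb}
Let $d\ge3$ and $\widehat\Phi_k=c|k|^{-2}$ for $k\neq0$. Let $f_\infty(v)$ be a probability density with a finite first moment, whose marginal in $(v_1,v_2)$ is an unstable equilibrium for the potential on $\T^2$ with the same coefficients. Along a sequence $N\to\infty$, there are configurations with $W_1(\mu_N(0),f_\infty)\to0$ and times $t_N=O(\log N)$ such that $\liminf W_1(\mu_N(t_N),f_\infty)>0$.
\end{corollary}

A Gronwall estimate between $\mu_N$ and a fixed Vlasov solution cannot reach $T_N$ unless its rate is exactly $\gamma$. We instead compare the particles with a solution $f$ of \eqref{Vlasov} driven by a small external field. This field is chosen by feedback, so as to copy the low frequencies of the force generated by $\mu_N-f$. It is random, but after discretization it takes at most $\exp(N^\theta)$ values, with $\theta$ small. We show that the likelihood ratio of the particles with respect to $f^{\otimes N}$ also stays below $\exp(N^\theta)$. Concentration estimates for independent particles then apply to the true particles, and the instability only has to be analyzed for the forced equation.

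The control of the likelihood ratio is a pathwise version of the relative entropy method of Jabin and Wang \cite{JW}. It relies on the inequality of Gin\'e, Lata\l a and Zinn \cite{GLZ}, which has also been used in mean field problems in \cite{DGR}. The distinction between fast and slow encounters is in the spirit of \cite{HJ,FP}. The passage from linear to nonlinear growth follows the bootstrap of \cite{GS,BGS}.

\begin{remark}
We do not prove Theorem \ref{thm-main} for the Coulomb force in dimension $d\ge3$. There the mean field limit is open even on bounded time intervals \cite{DJ,NN}. Corollary \ref{cor-Coulomb} uses symmetric configurations and gives no rate. For $d=1$ we miss the endpoint $\alpha=\frac12$ in Corollary \ref{cor-rates}: our configurations converge at the rate $O(N^{-1/2}\log N)$.

Instability at logarithmic times cannot hold for all configurations. In case {\bf A1}, a configuration that is invariant under translations by $n^{-1}\Z^d$ keeps this symmetry and feels a force $O(1/n)$. If it starts near $f_\infty$, it stays there for times $o(n)$.
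\end{remark}

Sections \ref{sec-spec} and \ref{sec-forced} are deterministic. Section \ref{sec-part} treats the particles, and Section \ref{sec-final} concludes.

\section{Spectral analysis}\label{sec-spec}

For $s=0,1,2$, let $Y_s$ be the completion of $\mathcal C_c^\infty(\T^d\times\R^d)$ for the norm
$$
\|g\|_s=\sum_{|\alpha|+|\alpha'|\le s}\kappa^{|\alpha'|}\big\|\la v\ra^{d+2}\partial_x^\alpha\partial_v^{\alpha'}g\big\|_\infty ,
$$
where $\kappa\in(0,1]$ is fixed in the next section. We have $\|g\|_1\le C\|g\|_0^{1/2}\|g\|_2^{1/2}$, and $W_1(f,\tilde f)\le C\|f-\tilde f\|_0$ for probability densities.

In all three cases $K$ is odd and $\|K(\cdot+y)-K\|_{L^1}\le C|y|^{1/2}$. Hence $E[f_\infty]=0$ and $|\widehat K_k|\le C|k|^{-1/2}$. Approximating $K$ in $L^1$ by trigonometric polynomials gives, for every $\eta>0$,
\begin{equation}\label{compact}
\|E[g]\|_{\mathcal C^s}\le\eta\|g\|_s+C_\eta\|g\|_0 .
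\end{equation}
The linearized operator is $Lg=-v\cdot\nabla_xg-E[g]\cdot\nabla f_\infty$. The bracket $\la w,\phi\ra$ stands for $\int\phi\,dw$.

\begin{proposition}\label{prop-spec}
The numbers $\gamma,m$ are well defined and $\Sigma$ is finite. There are $\gamma'\in(\gamma/2,\gamma)$ and a finite rank projection $P=\sum_j\la\cdot,\phi_j\ra e_j$, commuting with $L$, such that on $Y_0$
\begin{equation}\label{semigroup}
\|e^{tL}\|\le C\la t\ra^{m-1}e^{\gamma t},\qquad\|e^{tL}(1-P)\|\le Ce^{\gamma't},\qquad t\ge0 .
\end{equation}
Each $\phi_j$ has the form $e^{-ik\cdot x}(\lambda+ik\cdot v)^{-n}$ with $k\ne0$, $\Re\lambda=\gamma$ and $n\ge1$. For every finite measure $w$ and $t\ge1$, we have in $Y_0$
\begin{equation}\label{leading}
e^{tL}Pw=t^{m-1}\sum_\Sigma\frac{m\,e^{\lambda t}}{D_k^{(m)}(\lambda)}\la w,\phi_{k,\lambda}\ra e_{k,\lambda}+O\big(t^{m-2}e^{\gamma t}\max_j|\la w,\phi_j\ra|\big).
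\end{equation}
\end{proposition}

\begin{proof}
Free transport is a group of isometries of $Y_0$, and $g\mapsto E[g]\cdot\nabla f_\infty$ is a norm limit of finite rank operators. So the essential growth bound of $e^{tL}$ is at most $0$ \cite[Proposition IV.2.12]{EN}. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum in each half-plane $\Re\lambda\ge c>0$ consists of finitely many eigenvalues of finite multiplicity. Moreover, if $P$ is the spectral projection for those of largest real part, then $e^{tL}(1-P)$ grows at a strictly smaller exponential rate.

For $\Re\lambda>0$ and $g$ with finitely many Fourier modes in $x$, solving mode by mode gives
$$
(\lambda-L)^{-1}g=(\lambda+v\cdot\nabla_x)^{-1}g+\sum_k\frac{\la g,\phi_{k,\lambda}\ra}{D_k(\lambda)}e_{k,\lambda}.
$$
The unstable eigenvalues are therefore the zeros of the functions $D_k$, and distinct pairs $(k,\lambda)$ give independent eigenfunctions $e_{k,\lambda}$. Finally, $e^{tL}Pg$ is the sum of the residues of $e^{\lambda t}D_k(\lambda)^{-1}\la g,\phi_{k,\lambda}\ra e_{k,\lambda}$ on the line $\Re\lambda=\gamma$. Computing these residues gives the form of $P$, \eqref{leading}, and the first bound in \eqref{semigroup}.
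\end{proof}

\section{Forced Vlasov solutions}\label{sec-forced}

Let $\beta(t,x)$ be a field, piecewise constant in time, with $\|\beta(t)\|_{\mathcal C^2}\le\eps\le1$. We call $g$ a \emph{forced solution} if $f=f_\infty+g$ solves
\begin{equation}\label{forced}
\partial_tf+v\cdot\nabla_xf+\bar E\cdot\nabla_vf=0,\qquad\bar E=E[f]+\beta .
\end{equation}
Equivalently,
\begin{equation}\label{eq-g}
\partial_tg=Lg-E[g]\cdot\nabla_vg-\beta\cdot\nabla_vf .
\end{equation}
Differentiate the equation and integrate along characteristics. The commutator with $v\cdot\nabla_x$ exchanges a $v$-derivative for an $x$-derivative, and so gains a factor $\kappa$. In the sense of upper Dini derivatives, this gives
$$
\tfrac d{dt}\|g\|_2\le C\kappa\|g\|_2+C_\kappa\|\bar E\|_{\mathcal C^2}(1+\|g\|_2).
$$
We fix $\kappa$ so that $C\kappa\le\gamma/8$. By \eqref{compact},
\begin{equation}\label{energy}
\tfrac d{dt}\|g\|_2\le\tfrac\gamma4\|g\|_2+C\big(\|g\|_0+\|g\|_2^2+\eps\big).
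\end{equation}

\begin{lemma}\label{lem-stab}
Data in $Y_2$ at time $t_0$ generate a unique global forced solution, and $\|g(t)\|_2$ is bounded in terms of $\|g(t_0)\|_2$ and $t-t_0$. Suppose that two forced solutions, with possibly different fields of size at most $\eps$, satisfy $\|g\|_2,\|\tilde g\|_2\le M$ on $[t_0,t]$. Then
$$
\|(g-\tilde g)(t)\|_1\le Ce^{\Gamma(t-t_0)}\big(\|(g-\tilde g)(t_0)\|_1+\eps\big),
$$
where $C,\Gamma$ depend on $M$. There is $\eta_0>0$ such that one can take $\Gamma=5\gamma/4$ when $M,\eps\le\eta_0$.
\end{lemma}

\begin{proof}
Local existence is classical, and we give the a priori bounds. Let $q(t)=1+\int_{t_0}^t\|\bar E\|_\infty$ and $\rho=\int|f|\,dv$. Then $\|\rho\|_\infty\le Cq^d$, while $\|\rho\|_{L^1}$ is conserved. In case {\bf A3},
$$
\|E[f]\|_\infty\le C\|\rho\|_{L^1}^{1-1/d}\|\rho\|_\infty^{1/d}\le Cq ,
$$
and in the other cases $E[f]$ is bounded. Thus $q$ and $\|f\|_0$ are locally bounded. Next, $\|\nabla E[f]\|_\infty\le C\log(2+\|f\|_1)$. In case {\bf A3} this follows by cutting $K$ at a radius of order $(2+\|f\|_1)^{-1}$; in the other cases $\nabla K$ is a finite measure. The inequalities
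$$
\tfrac d{dt}\|f\|_1\le C(1+\|\bar E\|_{\mathcal C^1})\|f\|_1,\qquad
\tfrac d{dt}\|f\|_2\le C(1+\|\bar E\|_{\mathcal C^1})\|f\|_2+C\|\bar E\|_{\mathcal C^2}\|f\|_1
$$
now bound first $\|f\|_1$, and then $\|f\|_2$.

The difference $u=g-\tilde g$ solves
$$
\partial_tu+v\cdot\nabla_xu+\bar E\cdot\nabla_vu=-(E[u]+\beta-\tilde\beta)\cdot\nabla_v\tilde f .
$$
As for \eqref{energy},
$$
\tfrac d{dt}\|u\|_1\le\big(\tfrac\gamma4+C(M+\eps)\big)\|u\|_1+C\|u\|_0+C(1+M)\eps ,
$$
which gives the general bound. Now let $M,\eps\le\eta_0$, and set $y_s=\sup_{t'\in[t_0,t]}e^{-5\gamma(t'-t_0)/4}\|u(t')\|_s$. For small $\eta_0$, the last inequality yields $y_1\le C(\|u(t_0)\|_1+y_0+\eps)$. Since $\|\partial_tu-Lu\|_0\le C(\eta_0\|u\|_1+\eps)$, Duhamel's formula and \eqref{semigroup} yield $y_0\le C(\|u(t_0)\|_0+\eta_0y_1+\eps)$. These two bounds conclude the proof if $\eta_0$ is small.
\end{proof}

\begin{lemma}\label{lem-growth}
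There are $C_1,C_2,\eta_1>0$, with $C_1\eta_1\le\eta_0$, for which the following holds. Let $B>0$ be continuous on $[t_0,t_1]$, with $e^{-\gamma't}B(t)$ nondecreasing and $B(t_1)\le\eta_1$. Let $g$ be a forced solution with $\eps\le B(t_0)$ and $\|g(t_0)\|_2\le B(t_0)$. Suppose that
\begin{equation}\label{def-G}
G(t):=g(t)+\int_{t_0}^te^{(t-s)L}\big(E[g]\cdot\nabla_vg\big)(s)\,ds
\end{equation}
satisfies $\|G\|_0\le B$ on $[t_0,t_1]$. Then $\|g\|_2\le C_1B$ and $\|g-G\|_0\le C_2B^2$ on this interval.
\end{lemma}

\begin{proof}
As long as $\|g\|_2\le2C_1B$, the bound \eqref{semigroup} and $2\gamma'>\gamma$ give $\|g-G\|_0\le CC_1^2B^2$. If $\eta_1$ is small in terms of $C_1$, it follows that $\|g\|_0\le2B$ and $\|g\|_2^2\le B$. Then \eqref{energy} and $\gamma'>\gamma/4$ give $\|g\|_2\le CB$, with $C\geq1$ independent of $C_1$. Take $C_1$ equal to this constant and conclude by continuity.
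\end{proof}

We can now construct the limiting solutions. On $\mathcal E$, the operator $e^{tL}$ is defined for all real $t$, and $|e^{tL}a|=e^{\gamma t}|a|$. For real $n$, let $g^n_a$ be the solution with $\beta=0$ and $g_a^n(-n)=e^{-nL}a$. Lemma \ref{lem-growth}, with $G=e^{tL}a$ and $B=C|a|e^{\gamma t}$, provides $\eta_2>0$ such that
\begin{equation}\label{gn}
\|g^n_a(t)\|_2\le C|a|e^{\gamma t}\le\eta_0,\qquad\|g_a^n(t)-e^{tL}a\|_0\le C|a|^2e^{2\gamma t}
\end{equation}
whenever $t\ge-n$ and $|a|e^{\gamma t}\le\eta_2$.

\begin{proposition}\label{prop-Fa}
As $n\to\infty$, $f_\infty+g_a^n$ converges to a solution $F_a$ of \eqref{Vlasov} on $\R$, which is a probability density. For $|a|\le M$ and large $n$,
\begin{equation}\label{Cauchy}
\sup_{-n\le t\le S}\|F_a(t)-f_\infty-g_a^n(t)\|_1\le C_{M,S}\,e^{-\gamma n/4}.
\end{equation}
We have $F_a(t+s)=F_{e^{sL}a}(t)$, and $a\mapsto F_a$ commutes with translations in $x$. There is $\eta_3>0$ such that, for $|a|e^{\gamma t}\le\eta_3$,
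\begin{equation}\label{twosided}
\begin{gathered}
\|F_a(t)-f_\infty-e^{tL}a\|_0\le C|a|^2e^{2\gamma t},\\
C^{-1}|a|e^{\gamma t}\le W_1(F_a(t),f_\infty)\le C|a|e^{\gamma t}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
For $n'>n$, interpolation in \eqref{gn} gives $\|(g_a^{n'}-g_a^n)(-n)\|_1\le C_Me^{-3\gamma n/2}$. Apply Lemma \ref{lem-stab} with $\Gamma=5\gamma/4$ up to the time when $Me^{\gamma t}=\eta_2$, and then in its general form up to time $S$. This proves the convergence and \eqref{Cauchy}.

The mass of $f_\infty+g_a^n$ is one. The mass of its negative part is conserved, and tends to zero with $\|g^n_a(-n)\|_{L^1}$. So $F_a$ is a probability density. The symmetries follow from the construction, and the first line of \eqref{twosided} follows from \eqref{gn}. The second line follows from the first, because the dual Lipschitz norm is a norm on the finite-dimensional space $\mathcal E$.
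\end{proof}

\section{Shadowing of the particle system}\label{sec-part}

Fix $0<\theta\le10^{-3}$ and $M_0\ge1$. For large $N$, set
$$
h=N^\theta,\quad R=h^{1/(2d+3)},\quad\Delta=R^{-d-2},\quad\eps=h^2N^{-1/2},\quad\bar T=\gamma^{-1}\log N .
$$
We write $A\lesssim B$ for $|A|\le N^{o(1)}B$, where $o(1)$ is deterministic and uniform in time, in the particle labels and in the forcing. In particular $\bar T\lesssim1$. Constants in this section may depend on $\theta$ and $M_0$.

Let $\mathcal B$ be the set of fields on $[0,\bar T]$ of the form
$$
\beta(t,x)=\sum_{0<|k|\le R}\widehat K_k\,b_k(t)e^{ik\cdot x},\qquad b_{-k}=\bar b_k,
$$
where each $b_k$ is constant on the intervals $[n\Delta,(n+1)\Delta)$ and takes values in
$$
\{b\in N^{-1}(\Z+i\Z):|b|\le hN^{-1/2}\}.
$$
Then $\|\beta(t)\|_{\mathcal C^2}\le\eps$, and $\log\#\mathcal B\le CR^{2d+2}\log^2N\le h$.

For $\beta\in\mathcal B$, let $f=f_\infty+g$ solve \eqref{forced} with $g(0)=0$, and put $\nu=\mu_N-f$. Let $T^\beta$ be the largest $t\le\bar T$ such that
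$$
\sup_{[0,t]}\|g\|_2+\int_0^t\|g\|_2\le M_0 .
$$

\begin{proposition}\label{prop-shadow}
With probability tending to one, there is $\beta\in\mathcal B$ such that, for all $t\le T^\beta$ and all $j$,
\begin{gather}
W_1(\mu_N(t),f(t))\lesssim N^{-1/(3d)},\qquad|\la\nu(t),\phi_j\ra|\le\eps,\label{shadow1}\\
\Big|\int_0^t\big\la\nu,(E[\nu]-\beta)\cdot\nabla_v\phi_j\big\ra\,ds\Big|\le\frac hN.\label{shadow2}
\end{gather}
\end{proposition}

\paragraph{The reference solutions.}
Fix $\beta$, and let $\Psi_{t,s}$ be the characteristic flow of $\bar E$ on $[0,T^\beta]$. Since $\int_0^{T^\beta}\|\bar E\|_{\mathcal C^2}\le C$, velocities change by at most $C$ along this flow. With $\omega=\bar T^{-1/2}$,
\begin{equation}\label{omega}
\exp\Big(C\int_0^{T^\beta}\big(\omega+\omega^{-1}\|\bar E\|_{\mathcal C^1}\big)\Big)\le e^{C\sqrt{\bar T}}\lesssim1 .
\end{equation}
Gronwall's lemma in the norm $\omega|x|+|v|$ thus gives $|\nabla\Psi_{t,s}|+|\nabla^2\Psi_{t,s}|\lesssim1$. We have $f(t)=f_\infty\circ\Psi_{0,t}$ and $f+|\nabla f|\le C\la v\ra^{-d-2}$. By the rapid decay of $f_\infty$, we can choose $\Lambda\to\infty$ with $\Lambda\lesssim1$ such that, for all $\beta,t,x$,
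\begin{equation}\label{tail}
\int_{|v|\ge\Lambda}\big(\la v\ra f+|\nabla_vf|\big)\,dv\le N^{-10}.
\end{equation}

In what follows, $\varphi$ is either $\log f$ or one of the $\phi_j$; real and imaginary parts are treated separately. Let $\zeta$ be a smooth cutoff, equal to $1$ on $|v|\le2$ and supported in $|v|\le3$. Set
$$
\psi=\zeta(v/\Lambda)\nabla_v\varphi,\qquad\mathcal T\varphi=(\partial_t+v\cdot\nabla_x+\bar E\cdot\nabla_v)\varphi .
$$
Note that $\mathcal T\log f=0$. By \eqref{logder}, $\psi\lesssim1$, and $\varphi$, $\mathcal T\varphi$ have Lipschitz constants $\lesssim1$ in $z=(x,v)$ on $\{|v|\le2\Lambda\}$. In case {\bf A3}, $\psi$ also has Lipschitz constant $\lesssim1$ in $(t,z)$.

\paragraph{Decomposition of the force.}
We use the scales
$$
r_-=N^{-1.01},\quad r_+=N^{-0.99},\quad\tau=N^{-0.8},\quad\varrho_j=N^{-1/2+j/50}\quad(0\le j\le4).
$$
In case {\bf A3}, let $K_r=\chi(|x|/r)K$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. In the other cases let $K_r=0$. Write
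$$
K=K^{\rm lo}+K^{\rm mid}+K^{\rm sh}+K_{r_-},
$$
where $K^{\rm lo}$ is the projection of $K$ on the modes $|k|\le R$, and $K^{\rm sh}=K_{r_+}-K_{r_-}$. All these kernels are odd. Since $\|K_r\|_{L^1}\le Cr$,
\begin{equation}\label{Kmid}
\|K^{\rm mid}\|_\infty\le CN^{0.99},\qquad\|K^{\rm mid}\|_{L^2}\lesssim1,\qquad\sup_k|\widehat{K}^{\rm mid}_k|\le CR^{-1/2}.
\end{equation}
For an odd kernel $J$, put
$$
U_J(z,z')=\tfrac12J(x-x')\cdot(\psi(z)-\psi(z')),
$$
so that $\la\nu,\psi\cdot J\star\nu\ra=\la\nu\otimes\nu,U_J\ra$. Let $\bar U$ be obtained from $U_{K^{\rm sh}}$ by replacing $K^{\rm sh}(x-x')$ with its average along free motion,
$$
\mathbf 1_{|v|,|v'|\le2\Lambda}\ \frac1\tau\int_0^\tau K^{\rm sh}\big(x-x'+s(v-v')\big)\,ds .
$$
In case {\bf A3}, these kernels have mean zero in $x'$, while $f$ and $\psi$ are Lipschitz. Using the size of their supports, we get
\begin{equation}\label{means}
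\sup_z\Big|\int U(z,z')f(z')\,dz'\Big|\lesssim r_+\tau\qquad\text{for }U=U_{K^{\rm sh}},\ U_{K_{r_-}},\ \bar U .
\end{equation}

\begin{lemma}\label{lem-good}
Let $\beta\in\mathcal B$ and $t\le T^\beta$. Outside a set of $f(t)^{\otimes N}$-measure at most $e^{-12h}$, a configuration $(z_i)$ has the following properties, where $\nu=\frac1N\sum\delta_{z_i}-f(t)$.
\begin{enumerate}
\item[\rm(G1)] $\la\nu,u\ra\lesssim\sqrt{h/N}$ for $u=\phi_j$, $e^{ik\cdot x}$, $\zeta(v/\Lambda)ve^{ik\cdot x}$ and $\psi e^{ik\cdot x}$, with $|k|\le R$.
\item[\rm(G2)] $(K-K_{\varrho_0})\star\nu(x_i)\lesssim hN^{-1/2}$ for every $i$.
\item[\rm(G3)] $N\la\nu\otimes\nu,U_{K^{\rm mid}}\ra\lesssim hR^{-1/2}$.
\end{enumerate}
In case {\bf A3}, it also has the following properties.
\begin{enumerate}
\item[\rm(G4)] Each $x_i$ has $\lesssim h$ points $x_j$ within distance $3\varrho_0$. There are $\lesssim N^{0.02}$ pairs with $|x_i-x_j|\le2r_+$. There are $\lesssim N^2r_-\tau$ pairs with $|v_i|,|v_j|\le2\Lambda$ whose free motions come within distance $2r_-$ during $[0,\tau]$.
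\item[\rm(G5)] $\frac1N\sum_{i\ne j}\bar U(z_i,z_j)\lesssim\sqrt h$.
\end{enumerate}
We call such a configuration \emph{good} for $(\beta,t)$.
\end{lemma}

\begin{proof}
There are polynomially many conditions, so a failure probability $Ce^{-13h}$ for each suffices. (G1) is Hoeffding's inequality. (G2) and the first part of (G4) follow from Bernstein's inequality, conditionally on $z_i$. Indeed $\|K-K_{\varrho_0}\|_{L^2}\lesssim1$, $\|K-K_{\varrho_0}\|_\infty\le CN^{1/2}$, and $N\varrho_0^d\le1$ when $d\geq2$.

For the other properties we use Lemma \ref{lem-U} with $y=13h$. By \eqref{Kmid} and Plancherel's theorem, $U_{K^{\rm mid}}$ has $A_\infty\lesssim N^{0.99}$, $A_2\lesssim1$ and $A_{\rm op}\lesssim R^{-1/2}$. This gives (G3). The two pair counts in (G4) concern sets whose sections have measure $\lesssim r_+^2$ and $\lesssim r_-\tau$, respectively.

For $\bar U$, Jensen's inequality gives $A_2\lesssim1$ and Schur's test gives $A_{\rm op}\lesssim r_+$. On its support, $\psi(z)-\psi(z')\lesssim r_++|v-v'|$, and the averaged force is $\lesssim\min\{r_-^{-1},(\tau|v-v'|)^{-1}\}$. Hence $A_\infty\lesssim1/\tau$, and $N\la\nu\otimes\nu,\bar U\ra\lesssim\sqrt h$. By \eqref{means}, this is (G5).
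\end{proof}

\paragraph{Transfer to the true particles.}
Define the logarithm of the likelihood ratio,
$$
\ell^\beta(t)=\sum_i\big[\log f_\infty(Z_i(0))-\log f(t,Z_i(t))\big].
$$
The particle flow preserves Lebesgue measure. So for each fixed $\beta$ and $t$, and each Borel set $A$ of configurations,
\begin{equation}\label{dom}
\PP\big(Z(t)\in A,\ \ell^\beta(t)\le h\big)\le e^h\,f(t)^{\otimes N}(A).
\end{equation}

\begin{lemma}\label{lem-event}
With probability tending to one, the following hold for all $\beta\in\mathcal B$ at once.
\begin{enumerate}
\item[\rm(a)] The times $t\le T^\beta$ at which $\ell^\beta(t)\le h$ and $Z(t)$ is not good form a set of measure at most $e^{-9h}$.
\item[\rm(b)] $Z(0)$ is good, $\max_i|V_i(0)|\le\Lambda$, and $W_1(\mu_N(0),f_\infty)\le N^{-1/(3d)}$.
\end{enumerate}
In case {\bf A3}, moreover:
\begin{enumerate}
\item[\rm(c)] The times $t\le T^\beta$ at which $\ell^\beta(t)\le h$ and $\min_{i\ne j}|X_i-X_j|\le2e^{-3h}$ form a set of measure at most $e^{-7h/2}$, which does not contain $0$.
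\item[\rm(d)] At time $0$, at most $N^{0.2}$ pairs satisfy $|Z_i-Z_j|\le\varrho_2$, and no particle has two others within distance $\varrho_4$ in phase space.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrate \eqref{dom} in time and sum over $\beta$. The expected total measures in (a) and (c) are at most $\bar Te^{-10h}$ and $C\bar TN^2e^{-4h}$, and Markov's inequality applies. Part (b) follows from Lemma \ref{lem-good}, \eqref{tail}, and the estimate of Fournier and Guillin \cite[Theorem 1]{FG}:
\begin{equation}\label{FG}
\mathbb E\,W_1(\mu_N(0),f_\infty)\le
\begin{cases}CN^{-1/2}\log N,&d=1,\\ CN^{-1/(2d)},&d\ge2.\end{cases}
\end{equation}
In (d), the expected numbers of pairs and triples are at most $CN^2\varrho_2^4=CN^{0.16}$ and $CN^3\varrho_4^8=CN^{-0.36}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-shadow}]
We work on the event of Lemma \ref{lem-event} and choose $\beta$ recursively. Its values before time $n\Delta$ determine $f(n\Delta)$. On $[n\Delta,(n+1)\Delta)$, let $b_k$ be an admissible value nearest to $\hat\nu_k(n\Delta)$, where $\hat\nu_k=\la\nu,e^{-ik\cdot x}\ra$; we keep $b_{-k}=\bar b_k$. This defines a random element of $\mathcal B$, to which Lemma \ref{lem-event} applies.

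Let $\bar Z_i(t)=\Psi_{t,0}(Z_i(0))$. In case {\bf A3}, call two particles \emph{partners} if their initial distance in phase space is at most $\varrho_2$. By (d), a particle $i$ has at most one partner $i'$. The other particles, and all particles in cases {\bf A1} and {\bf A2}, are \emph{single}. Let $t_*\le T^\beta$ be the largest time such that, on $[0,t_*]$,
\begin{equation}\label{boot}
\ell^\beta\le h,\qquad|Z_i-\bar Z_i|\le
\begin{cases}\varrho_1&\text{if $i$ is single},\\ \varrho_3&\text{otherwise}.\end{cases}
\end{equation}
We will improve these bounds. All times below lie in $[0,t_*]$. We write $X_{ij}=X_i-X_j$ and $V_{ij}=V_i-V_j$.

\medskip\noindent\emph{Step 1: first consequences.}
We have $|V_i|\le2\Lambda$. In case {\bf A3}, also $|X_{ij}|\ge e^{-3h}$. Otherwise the pair would have spent a time at least $e^{-3h}/(4\Lambda)$ within distance $2e^{-3h}$, contradicting (c). All forces are thus bounded by $Ce^{3h}$. By (a), the times that are not good contribute at most $e^{-5h}$ to each integral below, and we omit them.

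Every time is within $e^{-8h}$ of a good time, and $\hat\nu_k$ and $\la\nu,\phi_j\ra$ are $e^{4h}$-Lipschitz. Hence these quantities are $\lesssim\sqrt{h/N}$ at all times. In particular $|b_k(n\Delta)-\hat\nu_k(n\Delta)|\le1/N$. Since $\frac d{dt}\hat\nu_k=-ik\cdot\la\nu,ve^{-ik\cdot x}\ra$, (G1) and \eqref{tail} give
\begin{equation}\label{feedback}
\hat\nu_k(t)-b_k(t)\lesssim R\Delta\sqrt{h/N},\qquad0<|k|\le R .
\end{equation}

\medskip\noindent\emph{Step 2: encounters between non-partners are fast (case {\bf A3}).}
Let $i,j$ not be partners, and let $I$ be an interval on which $|X_{ij}|\le3\varrho_0$. Set $(\varrho,\varrho')=(\varrho_1,\varrho_2)$ if both particles are single, and $(\varrho,\varrho')=(\varrho_3,\varrho_4)$ otherwise. By (d), their initial distance exceeds $\varrho'=N^{0.02}\varrho$. Hence $|\bar Z_i-\bar Z_j|\ge N^{-o(1)}\varrho'$ at all times.

On $I$ we have $|\bar X_i-\bar X_j|\le5\varrho$. So $\bar V_i-\bar V_j$ has size at least $N^{-o(1)}\varrho'$, and it varies by at most $C\varrho$. By \eqref{boot}, there is therefore a vector $u$ such that
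$$
|u|\ge N^{-0.47},\qquad|V_{ij}-u|\le|u|/2\quad\text{on }I .
$$
The component of $X_{ij}$ along $u$ increases at speed at least $|u|/2$, and $|X_{ij}|\ge e^{-3h}$. Consequently
\begin{equation}\label{fast}
\int_I\frac{dt}{|X_{ij}|}\le\frac{Ch}{|u|},\qquad\int_I\frac{|V_{ij}|}{|X_{ij}|}\,dt\le Ch .
\end{equation}

Now take for $I$ a maximal such interval on which $|X_{ij}|\le\varrho_0$ at some time. If $I\ne[0,t_*]$, then $|X_{ij}|=3\varrho_0$ at an endpoint. In that case $|I|\ge\varrho_0/|u|$, and $\int_I|K_{\varrho_0}(X_{ij})|\le Ch|I|/\varrho_0$. If $I=[0,t_*]$, this integral is at most $ChN^{0.47}$; for fixed $i$ this happens for $\lesssim h$ indices $j$, because $Z(0)$ is good. Summing, and using the first part of (G4), we find
\begin{equation}\label{shortforce}
\frac1N\sum_{j\ne i,i'}\int_0^{t_*}|K_{\varrho_0}(X_{ij})|\,dt\lesssim\frac{h^2}{N\varrho_0}+h^2N^{-0.53}\lesssim\eps .
\end{equation}

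\medskip\noindent\emph{Step 3: trajectories.}
Combine (G2) and \eqref{shortforce} with $|\beta|\le\eps$, $|K_{\varrho_0}\star f|\le C\varrho_0$ and $N^{-1}|K-K_{\varrho_0}|\le CN^{-1/2}$. This gives
\begin{equation}\label{Vi}
\dot V_i=\bar E(X_i)+\frac1NK(X_{ii'})+\mathfrak r_i,\qquad\int_0^{t_*}|\mathfrak r_i|\lesssim\eps ,
\end{equation}
where the middle term is absent if $i$ is single. In that case, differentiating $\Psi_{0,t}(Z_i(t))$ gives $Z_i-\bar Z_i\lesssim\eps\ll\varrho_1$.

For partners, $|\Phi(X_{ii'})|\le Ch$ by Step 1. The quantity
$$
H=\tfrac12|V_{ii'}|^2+\tfrac12\omega^2|X_{ii'}|^2+\tfrac2N\big(\Phi(X_{ii'})+Ch\big)
$$
satisfies $H(0)\le C\varrho_2^2$ and
$$
\dot H\le C\big(\omega+\omega^{-1}\|\bar E\|_{\mathcal C^1}\big)H+\sqrt{2H}\,\big(|\mathfrak r_i|+|\mathfrak r_{i'}|\big).
$$
By \eqref{omega}, $Z_i-Z_{i'}\lesssim\varrho_2$. The mutual force cancels in the equation for the midpoint of $Z_i$ and $Z_{i'}$. So the midpoint follows the reference flow up to a force whose time integral is $\lesssim\varrho_2$. It follows that $Z_i-\bar Z_i\lesssim\varrho_2\ll\varrho_3$.

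\medskip\noindent\emph{Step 4: the quadratic term.}
Let $Q=N\la\nu,(E[\nu]-\beta)\cdot\psi\ra$. We claim that
\begin{equation}\label{Q}
\int_0^tQ\,ds\lesssim hR^{-1/2}.
\end{equation}
By \eqref{feedback} and (G1), the contribution of $K^{\rm lo}\star\nu-\beta$ is $\lesssim R^{d+1}\Delta h=h/R$. That of $K^{\rm mid}$ is bounded by (G3). This proves the claim in cases {\bf A1} and {\bf A2}. In case {\bf A3}, \eqref{means} allows us to replace $\nu\otimes\nu$ with $\mu_N\otimes\mu_N$ in the two remaining terms. On a time window of length $\tau$, \eqref{boot} shows that velocities change by at most $C\varrho_3$. Positions therefore deviate from free motion by at most $C\tau\varrho_3=CN^{-1.24}\ll r_-$.

\emph{The kernel $K^{\rm sh}$.} Let $q(s)=\frac1N\sum_{i\ne j}U_{K^{\rm sh}}(Z_i(s),Z_j(s))$. By (G4), $q\lesssim N^{0.03}$ at good times. On a window $[s,s+\tau]$, replace the positions in $K^{\rm sh}$ by the free motions issued from time $s$, and freeze $\psi(Z_i)$ at time $s$. Each summand changes by
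$$
\lesssim\tau\varrho_3r_-^{-2}+\varrho_3r_-^{-1}\lesssim N^{0.78}.
$$
At any given time, only the pairs with $|X_{ij}|\le2r_+$ are affected. By (G4) and (G5), for good $s$,
$$
\frac1\tau\int_s^{s+\tau}q\lesssim\sqrt h+N^{-0.2}.
$$
Integrate over $s\in[0,t-\tau]$. The two boundary layers contribute $\lesssim\tau N^{0.03}$, so $\int_0^tq\lesssim\sqrt h$.

\emph{The kernel $K_{r_-}$, non-partners.} Consider a window $[s,s+\tau]\cap[0,t_*]$ with $s$ good. A pair that comes within distance $r_-$ during this window is among the $\lesssim N^2r_-\tau$ pairs of (G4). It stays within distance $3\varrho_0$ throughout the window. Since $U_{K_{r_-}}(Z_i,Z_j)\lesssim1+|V_{ij}|/|X_{ij}|$, \eqref{fast} bounds its contribution in absolute value by $\lesssim h/N$. Using the window at $s=0$ and averaging over the others, we obtain a total $\lesssim hNr_-=hN^{-0.01}$.

\emph{The kernel $K_{r_-}$, partners.} Here the force may be very large, and we use that $\psi$ is a gradient on $\{|v|\le2\Lambda\}$. By \eqref{Vi},
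$$
\frac d{dt}\big[\varphi(t,Z_i)-\varphi(t,\bar Z_i)\big]=\mathcal T\varphi(t,Z_i)-\mathcal T\varphi(t,\bar Z_i)+\psi(Z_i)\cdot\Big(\frac1NK(X_{ii'})+\mathfrak r_i\Big).
$$
Integrating, and adding the same identity for $i'$, gives $\frac1N\int_0^tU_K(Z_i,Z_{i'})\lesssim\varrho_3$. Also $\frac1NU_{K-K_{r_-}}(Z_i,Z_{i'})\lesssim\varrho_3/(Nr_-)=N^{-0.43}$. By (d), all partners together contribute $\lesssim N^{-0.23}$. This proves \eqref{Q}.

\medskip\noindent\emph{Step 5: conclusion.}
Since $\mathcal T\log f=0$ and $\int\nabla_vf\,dv=0$,
$$
\frac d{dt}\ell^\beta=-N\big\la\nu,(E[\nu]-\beta)\cdot\nabla_v\log f\big\ra .
$$
By \eqref{tail} and $\|E[\nu]\|_{L^1}\le C$, replacing $\nabla_v\varphi$ with $\psi$ in such an expression costs $O(N^{-9})$. Thus \eqref{Q} gives $\ell^\beta\le h/2$. Together with Step 3, this improves \eqref{boot}, so $t_*=T^\beta$.

For $\varphi=\phi_j$, \eqref{Q} gives \eqref{shadow2}. The second bound in \eqref{shadow1} was proved in Step 1. The first follows from (b) and
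$$
W_1(\mu_N(t),f(t))\le\varrho_3+\|\nabla\Psi_{t,0}\|_\infty W_1(\mu_N(0),f_\infty).\qedhere
$$
\end{proof}

\section{Escape in $W_1$ distance}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{thm-main}(i)]
Let $c_0=1/(3d)$. Choose $\theta\le10^{-3}$ so small that $4\theta<c_0$ and $6\theta<1-\gamma'/\gamma$. The second condition ensures that $h\eps e^{\gamma'T_N}\to0$.

Fix $M\ge1$ and $S\geq0$. The constant $M_0$ will be chosen in terms of them. Since $\la f_\infty,\phi_j\ra=0$, with probability at least $1-CM^{-2}-o(1)$ both the conclusion of Proposition \ref{prop-shadow} and the bound
\begin{equation}\label{initial}
\max_j|\la\mu_N(0),\phi_j\ra|\le MN^{-1/2}
\end{equation}
hold. We work on this event. Define $G$ by \eqref{def-G} with $t_0=0$. By \eqref{eq-g},
\begin{equation}\label{Gbeta}
G(t)=-\int_0^te^{(t-s)L}(\beta\cdot\nabla_vf)\,ds .
\end{equation}

\medskip\noindent\emph{A rough bound.}
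On $[0,T^\beta]$ we have $\|G\|_0\le B:=\eps(\log N)^{m+1}e^{\gamma t}$ for large $N$. Lemma \ref{lem-growth} applies while $B\le\eta_1$. Afterwards we use $\|g\|_2\le M_0$. In both cases,
\begin{equation}\label{rough}
\|g(t)\|_2\lesssim\eps e^{\gamma t},\qquad t\le T^\beta .
\end{equation}

\medskip\noindent\emph{The amplitude.}
Let $w=\mu_N-f_\infty=g+\nu$, and let $L^*$ be the transpose of $L$. For $\phi=\phi_j$, Newton's equations give
\begin{align*}
\frac d{dt}\la w,\phi\ra={}&\la w,L^*\phi\ra-\la E[g]\cdot\nabla_vg,\phi\ra\\
&+\la\nu,\bar E\cdot\nabla_v\phi\ra+\la g,E[\nu]\cdot\nabla_v\phi\ra+\la\nu,(E[\nu]-\beta)\cdot\nabla_v\phi\ra .
\end{align*}
The third and fourth terms pair $\nu$ with functions whose Lipschitz constants are at most $C(\|g\|_2+\eps)$. By \eqref{shadow1} and \eqref{rough}, they are $\lesssim N^{-c_0}\eps e^{\gamma t}$. By \eqref{shadow2}, the time integral of the last term is at most $h/N\le N^{-c_0}\eps$. Since $PL=LP$, we obtain
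$$
Pw(t)=P\mu_N(0)+\int_0^t\big[LPw-P(E[g]\cdot\nabla_vg)\big]\,ds+\mathcal R(t),\qquad\|\mathcal R(t)\|_0\lesssim N^{-c_0}\eps e^{\gamma t}.
$$
We solve this finite-dimensional linear equation. The remainder contributes $\mathcal R(t)+\int_0^tLe^{(t-s)L}\mathcal R(s)\,ds$, which obeys the same bound as $\mathcal R$. Moreover $\|Pw-Pg\|_0\le C\eps$ by \eqref{shadow1}, and $(1-P)G$ is controlled by \eqref{Gbeta} and \eqref{semigroup}. As $N^{-1/2}\le e^{-\gamma T_N}$, we conclude that for large $N$ and $t\le T^\beta$,
\begin{equation}\label{Gsharp}
\|G(t)-e^{tL}P\mu_N(0)\|_0\le N^{-c_0/2}e^{\gamma(t-T_N)}+h\eps e^{\gamma't}.
\end{equation}

\medskip\noindent\emph{The sharp bound.}
By \eqref{initial}, \eqref{Gsharp} and the definition of $T_N$, for $t\le\min(T^\beta,T_N)$,
$$
\|G(t)\|_0\le B(t):=CMe^{\gamma(t-T_N)}+h\eps e^{\gamma't},
$$
with $C$ independent of $M_0$. Also $|a_N|\le CM$. Choose $\sigma_M\le0$ with $CMe^{\gamma\sigma_M}\le\min(\eta_1,\eta_2)/2$. For large $N$, Lemma \ref{lem-growth} gives
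\begin{equation}\label{sharp}
\|g\|_2\le C_1B\le\eta_0,\qquad\|g-G\|_0\le C_2B^2\qquad\text{on }[0,\min(T^\beta,T_N+\sigma_M)].
\end{equation}
The integral of $\|g\|_2$ over this interval is at most $\eta_0/\gamma'$. If $g$ is bounded by $\eta_0$ at time $T_N+\sigma_M$, Lemma \ref{lem-stab} bounds it up to time $T_N+S$ in terms of $M$ and $S$ only. We can therefore choose $M_0=M_0(M,S)$ so that $T^\beta\ge T_N+S$.

\medskip\noindent\emph{Passage to the limit.}
Fix a large $n$. By \eqref{leading} and \eqref{aN}, $e^{(T_N-n)L}P\mu_N(0)=e^{-nL}a_N+o(1)$ in $Y_0$. Then \eqref{Gsharp}, \eqref{sharp} and interpolation yield
$$
\|g(T_N-n)-g^n_{a_N}(-n)\|_1\le C_Me^{-3\gamma n/2}+o(1).
$$
Apply Lemma \ref{lem-stab} with $\Gamma=5\gamma/4$ on $[-n,\sigma_M]$, and in its general form on $[\sigma_M,S]$. With \eqref{Cauchy}, we get
$$
\sup_{-n\le\sigma\le S}\|f(T_N+\sigma)-F_{a_N}(\sigma)\|_1\le C_{M,S}e^{-\gamma n/4}+o(1).
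$$
For $t\le T_N-n$, both $f(t)$ and $F_{a_N}(t-T_N)$ are within $C_Me^{-\gamma n}+o(1)$ of $f_\infty$, by \eqref{sharp} and \eqref{twosided}. Finally, $W_1(\mu_N,f)\to0$ uniformly by \eqref{shadow1}. Let $N\to\infty$, then $n\to\infty$, and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(ii) and (iii)]
For $(k,\lambda)\in\Sigma$ we have $k\ne0$, so $\phi_{k,\lambda}$ and $\phi_{k,\lambda}^2$ have mean zero under $f_\infty$. Each normalized sum in \eqref{aN} thus converges in law to a nondegenerate circular complex Gaussian. In particular, $\log|a_N|$ is tight.

Set $2\delta_0=C^{-1}\eta_3$, with the constants of \eqref{twosided}. Given $M$ and $\delta\le\delta_0$, there is $S$ with the following property. Whenever $|\log|a||\le M$, the distance $W_1(F_a(\sigma),f_\infty)$ is at most $\delta/2$ for all $\sigma\le-S$, and reaches $2\delta_0$ before time $S$. Thus (ii) follows from (i).

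If $\Sigma$ has two elements, then all elements of $\mathcal E$ with a given norm are translates of one another in $x$. By Proposition \ref{prop-Fa},
$$
W_1(F_a(\sigma),f_\infty)=y(\sigma+\gamma^{-1}\log|a|)
$$
for a fixed continuous function $y$ with $y(-\infty)=0$. The time $s(\delta)=\inf\{s:y(s)\ge\delta\}$ is nondecreasing in $\delta$, hence continuous outside a countable set. At a point of continuity, (i) gives
$$
\Theta_N^\delta-T_N+\gamma^{-1}\log|a_N|\to s(\delta)\qquad\text{in probability.}
$$
Now $|a_N|^2$ converges in law to a multiple of a standard exponential variable $\xi$, and $-\log\xi$ has the Gumbel law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-rates}]
Since $f_\infty$ is bounded, $N$ balls of radius $cN^{-1/(2d)}$ carry at most half of its mass if $c$ is small. So every configuration has $W_1(\mu_N(0),f_\infty)\ge\frac c2N^{-1/(2d)}$.

By Theorem \ref{thm-main}(ii), \eqref{FG} and Markov's inequality, for every large $N$ there is a configuration with $\Theta_N^{\delta_0}=T_N+O(1)$ whose initial distance is at most a constant times the bound in \eqref{FG}. This settles $\alpha=\frac1{2d}$ when $d\ge2$.

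For $\alpha<\frac1{2d}$, add to all velocities the same vector $u$, with $|u|=N^{-\alpha}$. The initial distance becomes $(1+o(1))N^{-\alpha}$. Equation \eqref{Newton} is Galilean invariant and $f_\infty$ does not depend on $x$. So the distance at any later time changes by at most $|u|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Coulomb}]
Draw $n$ independent points from $f_\infty$, and apply Theorem \ref{thm-main} to their projections on the first two coordinates of position and velocity. We obtain configurations that converge to $f_\infty$ as $n\to\infty$, and whose projections escape without collision, under the planar dynamics, at a time $t_n=O(\log n)$.

Replace each point by its translates under $\{0\}^2\times(p^{-1}\Z/\Z)^{d-2}$, so that $N=np^{d-2}$. By convexity this does not increase the initial distance to $f_\infty$. The dynamics preserves the symmetry. A particle feels no force from its own translates, because $K$ is odd. The force between two families is a Riemann sum. As $p\to\infty$, it converges to the planar Coulomb force in $\mathcal C^1_{\rm loc}$ away from $\{x_1=x_2=0\}$.

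For fixed $n$, the projected trajectories therefore converge to the planar ones, uniformly on $[0,t_n]$. Projection does not increase $W_1$, so it suffices to take $p=p(n)$ large.
\end{proof}

\appendix
\section{Flow and concentration estimates}

\paragraph{The particle flow.}
Case {\bf A1} is classical. In case {\bf A2}, the vector field in \eqref{Newton} is divergence free, locally of bounded variation, and of linear growth. It has a unique measure-preserving Lagrangian flow \cite{Amb}; see also \cite{Hau}.

In case {\bf A3}, the maximal flow off the collision set preserves the energy and Lebesgue measure. Since $|\Phi(x)|\le C(1+|\log|x||)$ and $d\ge2$, the function $\sum_{i\ne j}|v_i-v_j|/|x_i-x_j|$ is integrable on each sublevel set of the energy. By Fubini's theorem, along almost every trajectory each $\log|X_i-X_j|$ has bounded variation on bounded parts of the lifespan. Distances then stay bounded below and velocities stay bounded, so the trajectory is global.

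\paragraph{Quadratic statistics.}
Let $z_1,\dots,z_N$ be independent with density $f$, and let $\nu=\frac1N\sum\delta_{z_i}-f$. For a bounded symmetric kernel $U$, set
$$
A_\infty=\sup|U|,\qquad A_2=\sup_z\|U(z,\cdot)\|_{L^2(f)},\qquad A_{\rm op}=\|U\|_{L^2(f)\to L^2(f)} .
$$
We use the following inequality of Gin\'e, Lata\l a and Zinn \cite{GLZ}, in the undecoupled form given in \cite{HRB}. If $\int U(z,\cdot)f=0$ for all $z$, then for $y\ge1$, with probability at least $1-Ce^{-y}$,
\begin{equation}\label{GLZ}
\Big|\sum_{i\ne j}U(z_i,z_j)\Big|\le C\Big(N\|U\|_{L^2(f\otimes f)}\sqrt y+NA_{\rm op}y+\sqrt NA_2y^{3/2}+A_\infty y^2\Big),
\end{equation}
where $C$ is universal.

\begin{lemma}\label{lem-U}
Let $U$ be bounded, symmetric and zero on the diagonal, and let $1\le y\le\sqrt N$. With probability at least $1-Ce^{-y}$,
$$
N|\la\nu\otimes\nu,U\ra|\le C\big(A_2\sqrt y+A_{\rm op}y+A_\infty y^2/N\big).
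$$
If a symmetric set has sections of $f$-measure at most $p$, then with the same probability it contains at most $C(N^2p+y^2)$ pairs $(z_i,z_j)$ with $i\ne j$.
\end{lemma}

\begin{proof}
Let $U^\circ$ be obtained by centering $U$ in both variables. Then $N^2\la\nu\otimes\nu,U\ra=\sum_{i,j}U^\circ(z_i,z_j)$, and each diagonal term is at most $3A_2$ in absolute value. Centering multiplies $A_\infty$, $A_2$ and $A_{\rm op}$ by at most $4$. Now apply \eqref{GLZ} to $U^\circ$, using $\|U\|_{L^2(f\otimes f)}\le A_2$ and $y\le\sqrt N$.

For the second claim, let $U$ be the indicator of the set with the diagonal removed. Then $A_\infty\le1$, $A_2\le\sqrt p$ and $A_{\rm op}\le p$. The number of pairs is at most $N^2\la\nu\otimes\nu,U\ra+2N^2p$, and $N\sqrt{py}\le N^2p+y$.
\end{proof}

\end{document}
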